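# Uniform logarithmic Sobolev inequalities for Coulomb gases in every dimension and at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean-field Coulomb gas satisfies a logarithmic Sobolev inequality whose constant is independent of the number of particles. This holds in every dimension $d\ge2$ and at every fixed temperature, on the torus and in $\mathbb R^d$ with non-convex confinement. It also holds for log and Riesz gases with $0\le s\le d-2$. The starting point is the positivity argument that Grech and Seiringer use to bound the number of excitations of a trapped Bose gas.

## 1. Introduction

Let $d\ge2$, $0\le s<d$ and $\beta>0$. Put $g(z)=|z|^{-s}$ if $s>0$, and $g(z)=-\log|z|$ if $s=0$. The Coulomb case is $s=d-2$. Consider the probability measure

$$
\mathbb P_N(dx)\propto\exp\Big(-\frac\beta N\sum_{i<j}g(x_i-x_j)-\sum_i(V+B)(x_i)\Big)dx
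$$

on $(\mathbb R^d)^N$. We assume that $V\in C^2$, that $B$ is measurable, and that for some $k\ge2$ and $A\ge1$,

$$
z\cdot\nabla V\ge A^{-1}|z|^k-A,\qquad |\nabla V|+(\Delta V)_+\le A\langle z\rangle^{k-1},\qquad |B|\le A. \tag{A}
$$

Here $\langle z\rangle=(1+|z|^2)^{1/2}$. On the torus $\mathbb T^d$ we use the periodic kernel (Section 7), with $V$ constant and $|B|\le A$.

Does $\mathbb P_N$ satisfy a logarithmic Sobolev inequality (LSI) uniformly in $N$? Rosenzweig and Serfaty [RS] call this a well-known open problem.

### Previous results

- Rosenzweig and Serfaty [RS] treat dimension one with uniformly convex confinement.
- Rosenzweig [R] proves the uniform LSI for all $\beta$ when $d=2$, $s=0$ and the confinement is isotropic and quadratic. The proof uses complex analysis. That paper also announces a Poincaré inequality without smallness assumption for $d\ge3$, joint with Delgadino and Gvalani.
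- Becker and Menegaki [BM] prove a uniform Poincaré inequality for quadratically confined Coulomb gases at small coupling.
- Guillin, Liu, Nectoux and Wu [GLNW] prove the uniform LSI at small coupling for the Coulomb gas on $\mathbb T^2$, and for $0<s\le1$ on $\mathbb T^3$. They explain that their method fails for the Coulomb gas when $d\ge4$, because the kernel is then not square integrable.

### New results

**Theorem 1.** Let $d\ge2$, $0\le s\le d-2$ and $\beta>0$. On $\mathbb R^d$ under (A), and on $\mathbb T^d$, there is $C=C(d,s,\beta,k,A)$ such that

$$
\operatorname{Ent}_{\mathbb P_N}(f^2)\le C\int|\nabla f|^2\,d\mathbb P_N
$$

for all $N\ge2$ and all $f\in C_b^1$. No symmetry of $f$ is assumed.

As usual, this gives a spectral gap and exponential decay of entropy for the Langevin dynamics, at rates independent of $N$. To my knowledge, no uniform LSI was known at any $\beta>0$ for the Coulomb gas in $\mathbb R^3$, or in any dimension $d\ge4$.

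**Corollary 2.** Let $0\le s\le d-2$, and let $\mu=e^{-V-B}$ be a probability density with $V,B$ as in (A). Then the modulated Gibbs measures of [RS], which are proportional to
$$\exp\Big(-\frac\beta N\sum_{i<j}g(x_i-x_j)+\beta\sum_ig*\mu(x_i)\Big)\mu^{\otimes N},$$
satisfy an LSI uniformly in $N$.

This is the "uniform modulated LSI" that [RS] assume in their theorem on generation of chaos.

The first half of the proof is abstract. Let $m$ be a probability measure on a Polish space $X$, and let $W:X^2\to[0,\infty]$ be symmetric and measurable. We assume the following.

**(P)** For each $\varepsilon>0$ one can write $W=K+w$, where $K,w\ge0$,
$$K(x,y)=\langle\varphi(x),\varphi(y)\rangle,\qquad|\varphi|^2\le\kappa(\varepsilon)<\infty,\qquad\sup_x\int w(x,y)\,m(dy)\le\varepsilon,$$
and $\varphi$ is a measurable map into a separable real Hilbert space.

Write $\mathbb E_i$, $\operatorname{Var}_i$ and $\operatorname{Ent}_i$ for expectation, variance and entropy conditional on all coordinates except $x_i$.

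**Theorem 3.** Under (P), the probability measure proportional to $\exp(-\frac1N\sum_{i<j}W(x_i,x_j))\,m^{\otimes N}$ satisfies

$$
\operatorname{Ent}F\le C\sum_i\mathbb E\operatorname{Ent}_iF
$$

for all bounded $F\ge0$. The constant depends only on the function $\kappa$.

By linearization, the same inequality holds for variances. Theorem 3 applies to $\mathbb P_N$ for all $0\le s<d$. For $d-2<s<d$, I do not obtain the LSI itself.

### Method

In [GS, Lemma 1], Grech and Seiringer complete the square in an interaction of positive type around the self-consistent Hartree state. The error is of order one, however strong the coupling. The underlying positivity argument goes back to Onsager.

We complete the square around a self-consistent gas that retains the singular part of the interaction. This bounds a Radon–Nikodym derivative uniformly in $N$, even when the kernel is not square integrable. Doing so under every conditioning gives Theorem 3. A similar tilt is used for Ising models in [KLR].

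We then prove a one-particle LSI with an error coming from particles of unusually high energy. These particles are controlled collectively, by a virial estimate and a version of Dyson's nearest-neighbour lemma for the Bose gas [D, LY].

### Standard facts

Let $H(\cdot|\cdot)$ denote relative entropy. For (a)–(c) see [BGL, Section 5.1].

- **(a)** $\mathbb E_PG\le H(P|Q)+\log\mathbb E_Qe^G$.
- **(b)** (Rothaus) $\operatorname{Ent}((h+c)^2)\le\operatorname{Ent}(h^2)+2\mathbb Eh^2$ for all $c\in\mathbb R$.
- **(c)** (Holley–Stroock) If $P\le CQ$, then $\operatorname{Ent}_P\le C\operatorname{Ent}_Q$.
- **(d)** [DLM] If a Markov kernel $M$ satisfies $|M(x,E)-M(x',E)|\le1-c$ for all $x,x',E$, then $H(PM|QM)\le(1-c)H(P|Q)$.
- **(e)** On $\mathbb R^d$ or $\mathbb T^d$, the embedding $H^1\subset L^{2d/(d-1)}$, with Hölder's and Jensen's inequalities, gives
$$\int q\Psi^2\le C\|q\|_{L^d}\|\Psi\|_{H^1}^2,\qquad\int\Psi^2\log\frac{\Psi^2}{\|\Psi\|_2^2}\le C\|\Psi\|_{H^1}^2.$$

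## 2. Proof of Theorem 3

In this section constants depend only on $\kappa$. Freeze $N-n$ particles at arbitrary positions. The remaining ones have the law

$$
Q\propto\exp\Big(-\frac1N\sum_{i<j\le n}W(x_i,x_j)\Big)\nu^{\otimes n}.
$$

Here $\nu\propto e^{-U_0}m$ is a probability measure, with $U_0\ge0$ and $m(U_0)\le1+\kappa(1)$. Jensen's inequality gives $\nu\le Cm$. Thus (P) holds for $\nu$ with uniform constants, and $\sup_x\int W(x,y)\nu(dy)\le b$ for a constant $b$.

Given $a:X\to[0,\infty)$, call $G:X^n\to\mathbb R$ *$a$-Lipschitz* if $|G(x)-G(x')|\le a(x_j)+a(x_j')$ whenever $x$ and $x'$ differ only in coordinate $j$.

**Lemma 4.** If $0\le a\le1$ and $G$ is $a$-Lipschitz, then $\log\mathbb E_Qe^{G-\mathbb E_QG}\le Cn\,\nu(a^2)$.

*Proof.* Put $D=e^{2b}$ and $\varepsilon=1/(8D^2)$. Split $W=K+w$ with $\sup_x\int w(x,y)\nu(dy)\le\varepsilon$ and $|\varphi|^2\le C$. For bounded $v$, define the probability measure

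$$
R_v\propto\exp\Big(-\sum_iv(x_i)-\frac1N\sum_{i<j}w(x_i,x_j)\Big)\nu^{\otimes n}.
$$

*Step 1: concentration for $R_v$, when $v\ge0$ and $\nu(v)\le b$.* We combine a Dobrushin-type contraction with Chatterjee's exchangeable-pair argument [C]. In this step expectations refer to $R_v$.

Let $r_i(z|x)$ be the conditional density of $x_i$ with respect to $\nu$. By Jensen's inequality its normalizing constant lies in $[1/D,1]$. Hence $r_i\le D$. If $x,x'$ differ only at $j\ne i$, then

$$
|r_i(z|x)-r_i(z|x')|\le\frac{D^2}N\big(w(z,x_j)+w(z,x_j')+2\varepsilon\big). \tag{1}
$$

The operator $T$ with kernel $w+\varepsilon$ has norm at most $2\varepsilon$ on bounded functions, and also on $L^2(\nu)$ by Schur's test. Therefore $\bar a=\sum_{l\ge0}(T/4\varepsilon)^la$ satisfies

$$
a\le\bar a\le2,\qquad\nu(\bar a^2)\le4\nu(a^2),\qquad T\bar a\le4\varepsilon\bar a.
$$

Let $F$ be $\bar a$-Lipschitz, and view it as a function of $x_i=z$. The intervals $[F-\bar a(z),F+\bar a(z)]$ intersect pairwise, so they have a common point. Subtracting this point and using (1), we see that a change of $x_j$, $j\ne i$, changes $\mathbb E_iF$ by at most
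$$\Big(1+\frac1{2N}\Big)\big(\bar a(x_j)+\bar a(x_j')\big).$$
A change of $x_i$ has no effect. So with $\Pi=\frac1n\sum_i\mathbb E_i$, the function $\Pi F$ is $(1-\frac1{2n})\bar a$-Lipschitz.

It follows that $F=\sum_{l\ge0}\Pi^l(G-\mathbb EG)$ converges uniformly, is $2n\bar a$-Lipschitz, and solves $F-\Pi F=G-\mathbb EG$. Let $x^{(i)}$ be $x$ with coordinate $i$ resampled from its conditional law. Then

$$
\mathbb E[(G-\mathbb EG)e^{tG}]=\frac1{2n}\sum_i\mathbb E\Big[\big(F(x)-F(x^{(i)})\big)\big(e^{tG(x)}-e^{tG(x^{(i)})}\big)\Big].
$$

For $|t|\le1$, the last difference is at most $e^2|t|(\bar a(x_i)+\bar a(x^{(i)}_i))\,\mathbb E_ie^{tG}$ in absolute value. Since $r_i\le D$, the right side is bounded in absolute value by $C|t|n\nu(a^2)\mathbb Ee^{tG}$. Integrating in $t$ gives

$$
\log\mathbb E_{R_v}e^{t(G-\mathbb E_{R_v}G)}\le Ct^2n\nu(a^2),\qquad|t|\le1. \tag{2}
$$

Letting $t\to0$ and rescaling, we obtain for every bounded $\psi$

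$$
\operatorname{Var}_{R_v}\Big(\sum_i\psi(x_i)\Big)\le Cn\nu(\psi^2). \tag{3}
$$

*Step 2: completing the square.* Let $S=\sum_i\varphi(x_i)$. The function
$$\xi\mapsto\tfrac N2|\xi|^2+\log\mathbb E_{R_0}e^{-\langle\xi,S\rangle}$$
is continuous, convex and coercive, so it has a minimizer $\xi$. Put $v=\langle\xi,\varphi\rangle$ and $R=R_v$. The Euler–Lagrange equation is $N\xi=\mathbb E_RS$. It gives the Hartree-type equation

$$
v(z)=\frac1N\,\mathbb E_R\sum_iK(z,x_i).
$$

Thus $v\ge0$ and $\nu(v)\le b$, so Step 1 applies to $R$. Completing the square,

$$
\frac{dQ}{dR}\propto\exp\Big(-\frac{|S-\mathbb E_RS|^2}{2N}+\frac1{2N}\sum_i|\varphi(x_i)|^2\Big).
$$

The exponent is at most $C$. Summing (3) over an orthonormal basis gives $\mathbb E_R|S-\mathbb E_RS|^2\le Cn$. By Jensen's inequality, the normalizing constant is therefore bounded below. Hence $Q\le MR$ for a constant $M\ge1$.

*Step 3: transfer to $Q$.* Let $G'$ be an independent copy of $G$. Jensen's inequality, symmetry and (2) give

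$$
\begin{aligned}
\mathbb E_Qe^{G-\mathbb E_QG}&\le\mathbb E_{Q\otimes Q}\cosh(G-G')\\
&\le1+M^2\,\mathbb E_{R\otimes R}[\cosh(G-G')-1]\\
&\le1+M^2\big(e^{Cn\nu(a^2)}-1\big)\le e^{CM^2n\nu(a^2)}.\qquad\blacksquare
\end{aligned}
$$

**Lemma 5.** Let $n\ge2$ and $\theta=n/N$, and let $\rho$ be the one-particle marginal of $Q$. If $P$ has bounded density with respect to $Q$ and has marginals $P_i$, then

$$
\sum_iH(P_i|\rho)\le c_nH(P|Q),\qquad c_n=\min\{1+C\sqrt\theta,\ n-c\}.
$$

*Proof.* Write $H=H(P|Q)$. Let $P^{(i)}$ be the law in which $x_{<i}$ is drawn from $P$ and the other coordinates are drawn from $Q(\cdot|x_{<i})$. Let $\sigma_i$ be its $i$-th marginal. The chain rule and convexity give

$$
H(P^{(i)}|Q)\le H,\qquad\sum_iH(P_i|\sigma_i)\le H. \tag{4}
$$

Under both $Q$ and $P^{(i)}$, the density of $x_i$ given all the other coordinates is

$$
q(z|x)=\frac{e^{-U(z)}}{\nu(e^{-U})},\qquad U(z)=\frac1N\sum_{j\le n,\ j\ne i}W(z,x_j).
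$$

Since $\nu(U)\le b\theta$, we have $e^{-U}\le q\le e^{b\theta}$. It follows that $\mathbb E_QU(z)\le C\theta$, and then that $e^{-C\theta}\le d\rho/d\nu\le e^{C\theta}$. Consequently $r=d\sigma_i/d\rho\le e^{C\theta}$.

Put $u=r-1$ and $G(x)=\int u(z)q(z|x)\nu(dz)$. With $\|\cdot\|$ the norm of $L^2(\rho)$,
$$\|u\|^2=\mathbb E_{P^{(i)}}G-\mathbb E_QG.$$
As in (1), $NG$ is $a$-Lipschitz with $a(y)=C\int(W(y,z)+1)|u(z)|\nu(dz)$. We have $a\le C$, and $\nu(a^2)\le C\|u\|^2$ by Schur's test.

For a small constant $\tau$, Lemma 4 and (a) give $\tau N\|u\|^2\le H+C\tau^2n\|u\|^2$. Decreasing $\tau$ if necessary, we get

$$
H(\sigma_i|\rho)\le\|u\|^2\le CH/N. \tag{5}
$$

Next, for any $t>0$, (a) gives
$$\int\log r\,dP_i\le\frac1tH(P_i|\sigma_i)+\frac1t\log\int r^{1+t}d\rho.$$
Comparing second derivatives on $(0,e^{C\theta}]$ shows that
$$r^{1+t}-1-(1+t)(r-1)\le t(1+t)e^{Ct\theta}(r\log r-r+1).$$
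Since $H(P_i|\rho)=H(P_i|\sigma_i)+\int\log r\,dP_i$, we obtain

$$
H(P_i|\rho)\le(1+t^{-1})H(P_i|\sigma_i)+(1+t)e^{Ct\theta}H(\sigma_i|\rho). \tag{6}
$$

Take $t=\theta^{-1/2}$, sum over $i$, and use (4) and (5). This gives the constant $1+C\sqrt\theta$.

For the other constant, note that $\int\min\{q(z|x),q(z|x')\}\nu(dz)\ge\nu(e^{-U-U'})\ge e^{-2b}$. The kernel $x_1\mapsto Q(x_2\in\cdot\,|x_1)$ is a mixture of these densities, so (d) gives $H(\sigma_2|\rho)\le(1-e^{-2b})H$.

Put $\delta_i=H-H(P_i|\rho)\ge0$. Since $\sigma_1=\rho$, (4) gives $H(P_2|\sigma_2)\le\delta_1$. Now (6), with a small constant $t$, yields $\delta_2+(1+t^{-1})\delta_1\ge\frac12e^{-2b}H$. Thus $\sum_i\delta_i\ge cH$. ∎

We finish by the usual local-to-global induction, as in [CLV]. Let $e_n$ be the expected conditional entropy of $F$ when a uniformly chosen set of $n$ coordinates is left free. The chain rule and Lemma 5 give $e_{n-1}\ge(1-c_n/n)e_n$. For $N$ larger than a constant,

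$$
\prod_{n=2}^N\Big(1-\frac{c_n}n\Big)\ge\frac1N\prod_{n=2}^N\Big(1-\frac{2C}{\sqrt{nN}}\Big)\ge\frac cN.
$$

For the remaining $N$, use $c_n\le n-c$. In both cases $e_N\le CNe_1$, which is Theorem 3. ∎

## 3. Setup for the gas in $\mathbb R^d$

From now on, $c$ and $C$ depend only on $d,s,\beta,k,A$.

**The case $s>0$.** Let $W(x,y)=\beta|x-y|^{-s}$. Split the integral
$$|z|^{-s}=\Gamma(s/2)^{-1}\int_0^\infty t^{s/2-1}e^{-t|z|^2}dt$$
at $t=T$. The first part is bounded, continuous, nonnegative and of positive type. The second has $L^1$ norm $CT^{(s-d)/2}$. So (P) holds for $m\propto e^{-V-B}$.

**The case $s=0$.** Let $W=-\beta\log\varrho$, where $\varrho(x,y)=|x-y|/(\langle x\rangle\langle y\rangle)$. Replace $V$ by $V-\beta\frac{N-1}N\log\langle z\rangle$. This leaves $\mathbb P_N$ unchanged and preserves (A), with constants independent of $N$.

The function $\varrho$ is half the chordal distance under stereographic projection. Thus $\varrho^2=(1-t)/2$, where $t$ is the inner product of the two image points. For $0<r<1$, the kernel
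$$K=-\frac\beta2\log\frac{1-rt}{1+r}$$
is bounded and nonnegative. Its power series in $t$ shows that it is of positive type. Moreover,
$$0\le W-K\le\frac\beta2\log\Big(1+\frac{1-r}{\varrho^2}\Big)\le\beta\sqrt{1-r}\,\Big(\langle y\rangle+\frac{\langle y\rangle^2}{|x-y|}\Big).$$
So (P) holds again, uniformly in $N$.

**Notation.** Assume now that $s\le d-2$. We call $s=d-2>0$ the *Newtonian case*. Set $\gamma=0$ in that case and $\gamma=1$ otherwise. Put $\alpha=1-1/k$. After adding a constant to $V$, (A) gives

$$
1\le V\asymp\langle z\rangle^k,\qquad|\nabla V|+(\Delta V)_+\le CV^\alpha,\qquad\min\{z\cdot\nabla V,|\nabla V|^2\}\ge cV-C.
$$

The triangle inequality gives

$$
W(y,y')\ge c\min\{W(z,y),W(z,y')\}-C, \tag{7}
$$

$$
W(z,y')\le CW(y,y')\quad\text{if } s>0\text{ and }|z-y|\le|z-y'|. \tag{8}
$$

Define

$$
U_i=\frac1N\sum_{j\ne i}W(x_i,x_j),\qquad\Phi_i=V(x_i)+U_i,\qquad F_i=\nabla_i\Phi_i,\qquad\mathcal E=\mathbb E|\nabla f|^2.
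$$

**Energy thresholds.** Let $p=d^2$. Let $\lambda_0$ be a large integer, to be fixed at the end. Only constants written $C_{\lambda_0}$ may depend on it. Put

$$
n_\lambda(x)=\#\{j:\Phi_j(x)>\lambda\},\qquad\Lambda_0(x)=\min\{\lambda\in\mathbb N:\ \lambda\ge\lambda_0,\ n_\lambda(x)+1>N\lambda^{-p}\}.
$$

For $l=1,2,3$, let $\Lambda_l(x)$ be the minimum of $\Lambda_0(x')$ over all $x'$ that differ from $x$ in at most $l$ coordinates. These functions are measurable, since their sublevel sets are open.

A superscript $i$ denotes the minimum over $x_i$. Thus $\Lambda_l^i$ does not depend on $x_i$, and $\Lambda_{l+1}\le\Lambda_l^i\le\Lambda_l$.

## 4. One particle

Freeze all particles except $i$ at distinct points. Write $U$ and $\Phi$ for $U_i$ and $\Phi_i$ as functions of $z=x_i$, and set

$$
d\pi=e^{-\Phi}dz,\qquad D(h)=\int|\nabla h|^2d\pi.
$$

Jensen's inequality gives $\pi(\mathbb R^d)\asymp1$. Hence the conditional law of $x_i$ lies between $c\pi$ and $C\pi$. For bounded Lipschitz $h$, put $\Psi=he^{-\Phi/2}$ and

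$$
\mathcal Q(h)=\|\Psi\|_{H^1}^2+\int\big(|\nabla\Phi|^2+\gamma U\big)h^2d\pi.
$$

**Lemma 6.** We have

$$
\mathcal Q(h)\le CD(h)+C\int\Phi^\alpha h^2d\pi. \tag{9}
$$

Moreover, there is a constant $\delta>0$ such that, with $\chi_\mu(t)=\min\{1,e^{\delta(t-\mu)}\}$, for all $\mu>0$,

$$
\mathcal Q\big(h\chi_\mu(\Phi)\big)\le CD(h)+C\int\Phi^\alpha\chi_\mu(\Phi)^2h^2d\pi. \tag{10}
$$

*Proof.* The ground state transform, also used in [BM, GLNW], gives

$$
D(h)=\int\Big(|\nabla\Psi|^2+\tfrac14|\nabla\Phi|^2\Psi^2-\tfrac12\Delta\Phi\,\Psi^2\Big)dz,
$$

with derivatives taken away from the poles. At distance $r$ from a pole, $e^{-\Phi}$ vanishes to infinite order if $s>0$. If $s=0$, it is $O(r^{\beta/N})$ and $|\nabla\Phi|=O(1/r)$. As $d\ge2$, the boundary terms vanish and $\Psi\in H^1(\mathbb R^d)$.

We have $\Delta U\le C$ and $\Delta V\le C\Phi^\alpha$. This proves (9) apart from the term $\gamma U$. There are two cases with $\gamma=1$.

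- If $s<d-2$, then $-\Delta_zW(z,y)\ge c|z-y|^{-s-2}-C$. Hence $-\Delta U\ge cU-C\Phi^\alpha$, and the same identity controls $U$.
- If $d=2$, use (e) and the fact that $\log_+(1/|z|)\in L^d$.

When $s=0$, both cases use $W(z,y)\le C(1+\log\langle z\rangle+\log_+(1/|z-y|))$.

For (10), apply (9) to $h\chi_\mu(\Phi)$. Since $|\nabla\chi_\mu(\Phi)|\le\delta\chi_\mu(\Phi)|\nabla\Phi|$, the extra term can be absorbed when $\delta$ is small. ∎

**Lemma 7.** There is a function $q\ge0$, depending on the frozen points, with $\|q\|_{L^d}\le C$ and

$$
\Phi\,1_{\{\Phi\le\Lambda_0^i\}}\le C\lambda_01_{\{\Phi\le C\lambda_0\}}+C\big(|\nabla\Phi|^2+\gamma U\big)+q.
$$

*Proof.* Let $c_1$ be a small constant. Let $u$ be a power of $2$ with $\lambda_0/c_1\le u<\Lambda_0^i$. Call a frozen point $x_j$ *heavy* if
$$V(x_j)+\frac1N\sum_{l\ne i,j}W(x_j,x_l)>c_1u,$$
and *light* otherwise. The definition of $\Lambda_0$, at level $\lfloor c_1u\rfloor$, gives

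$$
\#\{\text{heavy points}\}+1\le CNu^{-p}. \tag{11}
$$

Let
$$\Gamma(z)=\frac1N\sum_{x_j\text{ heavy}}|z-x_j|^{-s-1}1_{\{|z-x_j|\le1\}}.$$
Since $s+1<d$, Markov's inequality gives $|\{\Gamma\ge1\}|\le Cu^{-p}$. Now consider $z$ with $u<\Phi(z)\le2u$.

Suppose $V(z)>u/2$. Then $|\nabla V(z)|^2\ge cu$. All frozen points within distance $1$ of $z$ are heavy, so $|\nabla U(z)|\le C+C\Gamma(z)$. As $u$ is large, either $|\nabla\Phi(z)|^2\ge cu$ or $\Gamma(z)\ge1$.

Suppose instead that $U(z)>u/2$. If $\gamma=1$, then $\Phi\le4\gamma U$ at $z$. In the Newtonian case, the heavy points contribute at most $C+C\Gamma(z)$ to $U(z)$. If $y$ is the nearest light point, (8) shows that the light points contribute at most $W(z,y)/N+Cc_1u$. So either $\Gamma(z)\ge1$, or $W(z,y)>Nu/4$ for some frozen $y$. The second alternative defines a set of measure at most
$$CN(Nu)^{-d/s}\le CN^{-2/d}\le Cu^{-2d},$$
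because (11) implies $N\ge cu^p$.

Thus $\Phi\le C(|\nabla\Phi|^2+\gamma U)$ on $\{u<\Phi\le2u\}$, outside a subset $E_u$ of measure at most $Cu^{-2d}$. The sets $E_u$ are disjoint. Take $q=\sum_u2u1_{E_u}$. ∎

**Proposition 8.** We have

$$
\operatorname{Var}_if+\operatorname{Ent}_i(f^2)\le C_{\lambda_0}\mathbb E_i|\nabla_if|^2+C\,\mathbb E_i\Big[f^2\Big(\Phi_i1_{\{\Phi_i>\Lambda_0^i\}}+e^{-\Lambda_0^i/2}\Big)\Big].
$$

*Proof.* Let $B_L$ be the ball of radius $L$ about the origin. Let $\bar f$ be a Lebesgue median of $f$ on $B_1$. Put $h=f-\bar f$, $\lambda=\Lambda_0^i$ and $I=\int\Phi h^2d\pi$. We may assume $D(h)>0$. By (9), $\|\Psi\|_{H^1}^2\le C(D(h)+I)$.

Use Lemma 7, then (e) and (9), and then $C\Phi^\alpha\le\Phi/2+C'1_{\{\Phi\le C'\}}$. This gives, for some $L=L(\lambda_0)\ge1$,

$$
I\le CD(h)+C\lambda_0\int_{B_L}h^2d\pi+2\int_{\Phi>\lambda}\Phi h^2d\pi. \tag{12}
$$

To treat the middle term, note that $\int_{B_L}(U+|\nabla U|)\,dz\le C_L$. For $t,M>0$, the function $\min\{h_+/t,1\}(1-U/M)_+$ vanishes on at least half of $B_1$. Apply the $L^1$ Poincaré inequality on $B_L$ to this function, and Markov's inequality to $\{U>M/2\}$. Do the same for $-h$. The result is

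$$
|\{|h|>t\}\cap B_L|\le C_L\big(e^{M/2}D(h)^{1/2}/t+1/M\big).
$$

Given $\eta>0$, choose $M$ large and then $t=C_{\eta,L}D(h)^{1/2}$, so that this measure is at most $\eta^d$. By (e),

$$
\int_{B_L}h^2d\pi\le C_{\eta,L}D(h)+C\eta\big(D(h)+I\big).
$$

For $\eta$ small in terms of $\lambda_0$, (12) becomes

$$
I\le C_{\lambda_0}D(h)+4\int_{\Phi>\lambda}\Phi h^2d\pi. \tag{13}
$$

We have $|f|\ge|\bar f|$ on at least half of $B_1$. By Jensen's inequality, that set has $\pi$-measure at least $c$. Hence $\bar f^2\le C\int f^2d\pi$. Also $\int_{\Phi>\lambda}\Phi\,d\pi\le Ce^{-\lambda/2}$. So the last integral in (13) is at most
$$2\int_{\Phi>\lambda}\Phi f^2d\pi+Ce^{-\lambda/2}\int f^2d\pi.$$

Finally, $\log h^2=\log\Psi^2+\Phi$. Facts (b), (c) and (e) therefore give
$$\operatorname{Var}_if+\operatorname{Ent}_i(f^2)\le C\big(\|\Psi\|_{H^1}^2+I\big)\le C\big(D(h)+I\big).\qquad\blacksquare$$

Put $Y=\sum_i\Phi_i1_{\{\Phi_i>\Lambda_1\}}$. Theorem 3 and Proposition 8 imply

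$$
\operatorname{Var}f+\operatorname{Ent}(f^2)\le C_{\lambda_0}\mathcal E+C\,\mathbb E\big[f^2\big(Y+Ne^{-\Lambda_1/2}\big)\big]. \tag{14}
$$

## 5. Particles of high energy

We now replace $Y$ by a quantity that is sublinear in the energies.

In the Newtonian case, (8) gives a constant $c_0\le1/2$ such that

$$
\Phi_i\ge c_0\Phi_j\quad\text{if $x_i$ is a nearest neighbour of $x_j$ and }|x_i-x_j|\le1. \tag{15}
$$

In the other cases take $c_0=1/2$. For $l=1,2,3$ set

$$
\mu_l=c_0^l\sqrt{\Lambda_l},\qquad\omega_{l,i}=\chi_{\mu_l}(\Phi_i)^2,\qquad T_l=\sum_i\Phi_i^\alpha\omega_{l,i}.
$$

Then $\mu_l^i\le\mu_l$, $\mu_{l+1}\le c_0\mu_l^i$ and $T_1\le T_2\le T_3$. Apply (10) to particle $i$ with $\mu=\mu_l^i$, and sum over $i$:

$$
\mathbb E\Big[f^2\sum_i\big(|F_i|^2+\gamma U_i\big)\omega_{l,i}\Big]\le C\mathcal E+C\,\mathbb E[f^2T_{l+1}],\qquad l=1,2. \tag{16}
$$

In the Newtonian case (16) does not control $U_i$. There we use the following lemma of Dyson type.

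**Lemma 9.** Let $s=d-2>0$ and $0<R\le N^{-1/d}$. Let $w\in C^1(0,R)$ satisfy $|w'(r)|\ge cN^{-1}r^{-d}$. Then, for locally Lipschitz $\psi$,

$$
\int_0^R(Nr^d)^{-s/d}\psi^2r^{d-1}dr\le C\int_0^R\big(\psi'^2+w^2\psi^2\big)r^{d-1}dr.
$$

*Proof.* Call the last integral $I$, and put $r_0=N^{-1/s}$. Let $t\le\min\{R,r_0\}$ and $\Omega=N^{-1}t^{-d}$. Then $\Omega^{-1/2}\le t$, so we can divide $(t/2,t)$ into intervals $J$ of length comparable to $\Omega^{-1/2}$.

Since $w$ is monotone, $|w|\ge c\sqrt\Omega$ on at least half of each $J$. Poincaré's inequality gives $\Omega\int_J\psi^2\le C\int_J(\psi'^2+w^2\psi^2)$. Summing over $J$ and over a dyadic decomposition,

$$
\int_0^{\min\{R,r_0\}}(Nr^d)^{-1}\psi^2r^{d-1}dr\le CI.
$$

As $Nr^d\le1$, this handles the range $r\le r_0$.

If $R>r_0$, the same bound provides $r_1\in(r_0/2,r_0)$ with $\psi(r_1)^2\le CNI$. For $r>r_1$,
$$|\psi(r)-\psi(r_1)|^2\le I\int_{r_0/2}^\infty t^{1-d}dt\le CNI.$$
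The range $r>r_0$ therefore contributes at most $CN^{1-s/d}R^2I\le CI$. ∎

**Proposition 10.** $\mathbb E[f^2Y]\le C\mathcal E+C\,\mathbb E[f^2T_3]$.

*Proof. Step 1: a pointwise virial estimate.* Fix a configuration of distinct points, and let $\lambda=\Lambda_1(x)$. Let $\zeta:[0,\infty)\to[0,1]$ be a fixed smooth function that vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$.

The vector field $Z(z)=\zeta(V(z)/\lambda)z$ is $C$-Lipschitz, because $|z||\nabla V|\le CV$. Since $\nabla g$ is odd, the pair forces enter $\sum_iZ(x_i)\cdot\nabla_iU_i$ through the terms $(Z(x_i)-Z(x_j))\cdot\nabla g(x_i-x_j)$. Hence

$$
\Big|\sum_iZ(x_i)\cdot\nabla_iU_i\Big|\le C\sum_{i:\,V(x_i)>\lambda/4}(U_i+1).
$$

Now use $\nabla V(x_i)=F_i-\nabla_iU_i$, the bound $z\cdot\nabla V\ge cV-C$, and Young's inequality with $|z|^2\le CV$. This gives

$$
\sum_{i:\,V(x_i)>\lambda/2}V(x_i)\le C\sum_{i:\,V(x_i)>\lambda/4}\big(|F_i|^2+U_i+1\big).
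$$

Since $\Phi_i\le2\max\{V(x_i),U_i\}$, it follows that

$$
Y\le C\sum_{i:\,\Phi_i>\Lambda_1/4}\big(|F_i|^2+U_i+1\big). \tag{17}
$$

Every index in this sum has $\Phi_i>\mu_1$, and so $\omega_{1,i}=1$. If $\gamma=1$, (16) finishes the proof. In the Newtonian case it remains to bound the terms $U_i$.

*Step 2: reduction to nearest neighbours.* Let $J=\{j:\Phi_j>\mu_1\}$, and let $i$ occur in (17). Apply (8) with the point outside $J$ that is nearest to $x_i$. It shows that the points outside $J$ contribute at most $C\mu_1$ to $U_i$. Moreover $\mu_1\le C\Phi_i^{1/2}\le C\Phi_i^\alpha$.

Let $x_{\iota(j)}$ be the nearest neighbour of $x_j$, which is almost surely unique, and let $a_j$ be their distance. Charge each pair in $J$ to a member with the smaller value of $a_j$. The points $x_l$ with $a_l\ge a_j$ are $a_j$-separated, so the $n$-th closest of them to $x_j$ lies at distance at least $ca_jn^{1/d}$. The energy charged to $j$ is thus at most $C(Na_j^d)^{-s/d}$.

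Fix a small constant $r_*\le1$ and put $\ell=r_*N^{-1/d}$. We have shown that

$$
\sum_{i:\,\Phi_i>\Lambda_1/4}U_i\le CT_1+C\sum_j(Na_j^d)^{-s/d}1_{\{a_j<\ell\}}\,\omega_{1,j}. \tag{18}
$$

*Step 3: Dyson's argument.* Freeze all particles except $j$, and divide space into the Voronoi cells of the frozen points. In the cell of $x_i$, write $x_j=x_i+re$ with $|e|=1$. Along this ray,
$$w(r):=e\cdot F_i=\text{const}+\frac{\beta s}Nr^{1-d}.$$
Indeed, $F_i$ belongs to the frozen particle $i$, so only one of its terms depends on $x_j$.

The cells are convex. We may therefore apply Lemma 9 on each ray, up to the boundary of the cell or to distance $\ell$, whichever comes first. Take $\psi=f\chi e^{-\Phi_j/2}$ with $\chi=\chi_{\mu_1^j}(\Phi_j)$. Integrating over directions and summing over cells gives

$$
\mathbb E_j\big[f^2\chi^2(Na_j^d)^{-s/d}1_{\{a_j<\ell\}}\big]\le C\mathcal Q(f\chi)+C\,\mathbb E_j\big[f^2\chi^2|F_{\iota(j)}|^21_{\{a_j<\ell\}}\big].
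$$

On the left, $\chi^2\ge\omega_{1,j}$. On the right, note that $\chi_\mu(t)\le\chi_{c_0\mu}(t')$ whenever $t'\ge c_0t$. Together with (15) and $\mu_2\le c_0\mu_1^j$, this gives $\chi^2\le\omega_{2,\iota(j)}$ when $a_j<\ell$.

Two points with the same nearest neighbour subtend an angle of at least $60^\circ$ at that neighbour. So each $i$ equals $\iota(j)$ for at most $C$ indices $j$. Take expectations and sum over $j$. By (10), and by (16) with $l=2$, the right sides add up to at most $C\mathcal E+C\,\mathbb E[f^2T_3]$. With (17) and (18), this proves the proposition. ∎

## 6. Proof of Theorem 1 in $\mathbb R^d$

Let $J=\{i:\Phi_i>\mu_3/2\}$ and $S=\sum_{i\in J}\Phi_i$.

**Lemma 11.** For large $\lambda_0$,

$$
T_3+Ne^{-\Lambda_1/2}\le\varepsilon(\lambda_0)(1+S)\qquad\text{and}\qquad\mathbb Ee^{S/4}\le2,
$$

where $\varepsilon(\lambda_0)\to0$ as $\lambda_0\to\infty$, uniformly in $N$.

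*Proof.* Let $x$ and $x'$ differ only in coordinate $i$, and let $\lambda\ge c\lambda_0$. Suppose $j\ne i$ and $\Phi_j(x')>\lambda$. Then $\Phi_j(x)>\lambda/2$ or $W(x_j,x_i')>N\lambda/2$. If at least two indices satisfy the second alternative, (7) gives $\Phi_j(x)>c\lambda$ for all of them. Therefore
$$n_\lambda(x')\le n_{c\lambda}(x)+2.$$

Apply this three times, starting from $\lambda=\Lambda_3(x)$ and a configuration attaining that minimum. Since $\mu_3/2\le c\Lambda_3$ for large $\lambda_0$, we obtain

$$
N\le(|J|+7)\Lambda_3^p. \tag{19}
$$

On the other hand,
$$T_3+Ne^{-\Lambda_1/2}\le(\mu_3/2)^{\alpha-1}S+N\big(\mu_3e^{-\delta\mu_3}+e^{-\Lambda_3/2}\big).$$
The first claim follows from (19), because $|J|\le S$ and $\mu_3=c_0^3\sqrt{\Lambda_3}$.

For the second claim, fix a set $I$ of $t$ indices and condition on the other particles. Let $H_I$ be $\sum_{i\in I}V(x_i)$ plus the interaction energy of all pairs that meet $I$. Since $W\ge0$,
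$$\frac12\sum_{i\in I}\Phi_i\le H_I-\frac12\sum_{i\in I}V(x_i).$$
The conditional partition function is at least $c^t$, by Jensen's inequality under $m^{\otimes t}$. Hence $\mathbb E\exp(\frac12\sum_{i\in I}\Phi_i)\le C^t$.

On the event $\{\Lambda_3=\lambda,\ J=I\}$ with $t\ge1$, we have $S\ge ct\sqrt\lambda$. By (19) we also have $N\le8t\lambda^p$. For such $t$ there are at most $(eN/t)^t\le(8e\lambda^p)^t$ sets $I$. Therefore

$$
\mathbb Ee^{S/4}\le1+\sum_{\lambda\ge\lambda_0}\sum_{t\ge1}\big(C\lambda^pe^{-c\sqrt\lambda}\big)^t\le2.\qquad\blacksquare
$$

By (a) and Lemma 11, $\mathbb E[f^2S]\le4\operatorname{Ent}(f^2)+4\mathbb Ef^2$. Combining this with (14), Proposition 10 and Lemma 11 gives

$$
\operatorname{Var}f+\operatorname{Ent}(f^2)\le C_{\lambda_0}\mathcal E+C\varepsilon(\lambda_0)\big(\operatorname{Ent}(f^2)+\mathbb Ef^2\big).
$$

The last constant $C$ does not depend on $\lambda_0$. Fix $\lambda_0$ so that $C\varepsilon(\lambda_0)\le1/2$. For $f$ of mean zero we obtain
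$$\mathbb Ef^2+\operatorname{Ent}(f^2)\le2C_{\lambda_0}\mathcal E.$$
Rothaus' inequality (b) then gives $\operatorname{Ent}(f^2)\le4C_{\lambda_0}\mathcal E$ for every $f$. ∎

## 7. The torus and the modulated measures

**Theorem 1 on $\mathbb T^d$.** Let $p_t$ be the heat kernel. The periodic kernel is

$$
g_{\mathbb T}=c_{d,s}\int_0^\infty t^{(d-s)/2-1}(p_t-1)\,dt,
$$

normalized so that $g_{\mathbb T}-g$ is smooth near $0$. It is smooth elsewhere. Take $V=1$ and $W(x,y)=\beta g_{\mathbb T}(x-y)+b_0$.

For $\tau\le1$, put $w=\beta c_{d,s}\int_0^\tau t^{(d-s)/2-1}p_t\,dt$. Its integral tends to zero with $\tau$. If $b_0$ is large, independently of $\tau$, then $K=W-w$ is at least $1$. It is also bounded and has nonnegative Fourier coefficients. So (P) holds.

Sections 3–6 now apply, with geodesic distance and the following changes.

1. Properties (7) and (8), and the bounds on $W$, $\nabla W$ and $\Delta W$, follow from $W\ge1$ and the smoothness of $g_{\mathbb T}-g$.
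2. In Proposition 8, both $B_1$ and $B_L$ are replaced by $\mathbb T^d$.
3. The case $V>u/2$ of Lemma 7 does not occur. Inequality (17) is immediate, since $\Phi_i=1+U_i$.
4. In Step 3 of Proposition 10, $w(r)$ acquires a smooth term with derivative $O(1/N)$. Choose $r_*<1/10$ so small that $|w'(r)|\ge cN^{-1}r^{-d}$ for $r\le r_*$. The statements about Voronoi cells and angles follow by lifting to the periodic configuration in $\mathbb R^d$. ∎

**Proof of Corollary 2.** If $s>0$, then $g*\mu$ is bounded and can be included in $B$. If $s=0$, then
$$g*\mu(x)+\log\langle x\rangle=\int\big(\beta^{-1}W(x,y)-\log\langle y\rangle\big)\mu(dy)$$
is bounded by Section 3, and $V+\beta\log\langle x\rangle$ satisfies (A) with a larger $A$. Theorem 1 applies in both cases. ∎
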